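\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corl}[thm]{Corollary}
\newtheorem*{straight}{Straightness Lemma}
\newtheorem*{conjA}{Conjecture (A)}
\newtheorem*{conjB}{Conjecture (B)}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\Min}{\operatorname{Min}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Laws, torsion and twisted conjugacy in CAT(0) groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a subgroup of a CAT(0) group either is virtually abelian or satisfies no law. In the second case it has infinite girth if it is finitely generated, and each of its automorphisms of finite outer order has infinite Reidemeister number. We also prove that a finitely generated group acting on a CAT(0) Euclidean complex with finitely many shapes has a global fixed point whenever each of its elements has a fixed point. The main tool is a version of Delzant's Lemma for CAT(0) spaces, in which independent random walks replace independent loxodromic isometries.

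\smallskip\noindent
{\bf 2020 Mathematics Subject Classification~} Primary 20F67; Secondary 20F65, 20E10, 20E45, 20F50, 60B15.

\smallskip\noindent
{\bf Keywords\ \ } CAT(0) groups, group laws, girth, locally elliptic actions, twisted conjugacy.
\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

Let $G$ be a group. A nontrivial element $v$ of a free group $F(x_1,\dots,x_m)$ is a \emph{law} of $G$ if $v(g_1,\dots,g_m)=1$ for all $g_1,\dots,g_m\in G$. Solvable groups and groups of finite exponent satisfy laws, while groups with a nonabelian free subgroup do not. A finitely generated group has \emph{infinite girth} if, for every $N$, it has a finite generating set with no nontrivial relation of length less than $N$. A \emph{CAT(0) group} is a group acting properly and cocompactly by isometries on a proper CAT(0) space.

A long-standing problem asks whether CAT(0) groups satisfy the Tits alternative: must a subgroup which is not virtually abelian contain a nonabelian free group? See~\cite{Bes}. The answer is positive for hyperbolic groups, for linear CAT(0) groups, for cubulated groups~\cite{SW}, and for groups acting geometrically on $2$-dimensional CAT(0) complexes~\cite{BB,OP}. For general CAT(0) groups, Adams and Ballmann~\cite{AB} proved that amenable subgroups are virtually abelian.

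A law is the other classical reason for a group to have no free subgroups, and it does not force amenability, as the free Burnside groups of large odd exponent show. This leaves the question of which subgroups of a CAT(0) group can satisfy a law. Its simplest case, the law $x^k$, is Swenson's question whether a CAT(0) group can contain an infinite torsion subgroup~\cite{Swe,Bes}. We answer the question for all laws.

\begin{thm}\label{thm:1}
Let $G$ be a subgroup of a CAT(0) group. Then either $G$ is finitely generated and virtually abelian, or $G$ satisfies no law. In the second case, if $G$ is finitely generated, then it has infinite girth. In particular, torsion subgroups of CAT(0) groups are finite.
\end{thm}

No assumption is made on the dimension or on the cell structure of the space, and no rank one isometry is needed. For earlier results on girth, see~\cite{Akh} for hyperbolic and linear groups and~\cite{ABGM} for cubical actions.

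Our method comes from the study of twisted conjugacy. For an automorphism $\varphi$ of $G$, the \emph{Reidemeister number} $R(\varphi)$ is the number of orbits of the action $x\cdot g=xg\varphi(x)^{-1}$ of $G$ on itself, and $G$ has \emph{property $R_\infty$} if this number is infinite for every $\varphi$. Soroko and Vaskou~\cite{SV} establish this property for several classes of Artin groups by means of Delzant's Lemma~\cite[Lemma~3.4]{LL}. The lemma says that if a group $\Gamma$ acts non-elementarily on a hyperbolic space and $\Gamma/K$ is abelian, then each coset of $K$ contains infinitely many conjugacy classes. The proof given in~\cite[Section~5]{SV} finds elements of the coset whose powers trace broken geodesics with small Gromov products. It then applies a local-to-global estimate and concludes that the stable translation length is unbounded on the coset. We carry out this scheme without hyperbolicity. Theorem~\ref{thm:1} rests on the case $K=1$ of the outcome.

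\begin{thm}\label{thm:2}
Let $G$ be a subgroup of a CAT(0) group, and suppose that $G$ is not virtually abelian.
\begin{enumerate}
\item If $K$ is a normal subgroup such that $G/K$ satisfies a law, then every coset of $K$ meets infinitely many conjugacy classes of $G$.
\item If an automorphism $\varphi$ has finite order in $\Out(G)$, then $R(\varphi)=\infty$. In particular, $G$ has property $R_\infty$ if $\Out(G)$ is finite.
\end{enumerate}
\end{thm}

Part (2) was proved by Soroko~\cite{Sor} for graph automorphisms of infinite Coxeter groups, using translation lengths in the Davis complex.

The method also applies to actions which are neither proper nor cocompact. The next theorem is known with ``amenable'' in place of ``satisfying a law''~\cite{AB,CL}. The notions of dimension are recalled in Section~\ref{sec4}.

\begin{thm}\label{thm:3}
Let $G$ be a countable group satisfying a law, acting by isometries on a complete CAT(0) space $X$ which is proper or has finite telescopic dimension. Then $G$ fixes a point of $\partial X$ or preserves a flat in $X$.
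\end{thm}

An action is \emph{locally elliptic} if every element has a fixed point. Norin, Osajda and Przytycki~\cite{NOP} conjectured that finitely generated torsion groups cannot act on finite-dimensional CAT(0) complexes without a global fixed point, and they proved this in dimension $2$ under mild assumptions. Haettel and Osajda~\cite{HO} extended the conjecture to locally elliptic actions and proved it for several classes of complexes. For buildings it is due to Marquis~\cite{Mar}. Izeki and Karlsson~\cite{IK} obtained a fixed point for torsion groups of subexponential growth. We prove the conjecture for all CAT(0) Euclidean complexes with finitely many shapes.

\begin{thm}\label{thm:4}
Let $G$ be a finitely generated group acting by isometries on a complete CAT(0) space $X$. If either
\begin{itemize}
\item $X$ is a piecewise Euclidean polyhedral complex with finitely many shapes, and the action is cellular and locally elliptic, or
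\item $X$ has finite geometric dimension and $G$ has finite exponent,
\end{itemize}
then $G$ has a fixed point in $X$.
\end{thm}

The proofs use random walks. That a walk of positive drift follows a geodesic in a CAT(0) space is a theorem of Karlsson and Margulis~\cite{KM}. We do not need it, but it is the intuition behind our argument. Cutting a random element into two independent halves is a familiar device for linear groups and hyperbolic spaces~\cite{Aou,MT,TT}. The use of drift in fixed point problems, together with rescaled ultralimits, follows Izeki~\cite{Iz} and Izeki--Karlsson~\cite{IK}. We also recall, but could not confirm, recent announcements by Izeki--Ji and by Coulon--Guirardel on torsion groups acting on CAT(0) spaces. We therefore claim no priority for the special cases of Theorems~\ref{thm:1} and~\ref{thm:4} that concern torsion groups.

Section~\ref{sec2} states our main tool, the Straightness Lemma, and derives from it a CAT(0) form of Delzant's Lemma. Theorems~\ref{thm:1} and~\ref{thm:2} are proved in Section~\ref{sec3}, and Theorems~\ref{thm:3} and~\ref{thm:4} in Section~\ref{sec4}. Section~\ref{sec5} contains the proof of the Straightness Lemma. In Section~\ref{sec6} we describe what remains open.

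\section{Preliminaries on drift and translation length}\label{sec2}

Let $\Gamma$ be a countable group acting by isometries on a CAT(0) space $X$. Fix $o\in X$ and write $|g|=d(o,go)$. The \emph{stable translation length} $\tau(g)=\lim_k|g^k|/k$ is independent of $o$ and invariant under conjugation.

We call a probability measure $\mu$ on $\Gamma$ \emph{admissible} if it is symmetric, its support generates $\Gamma$, and $\sum_g\mu(g)|g|^2<\infty$. Such measures exist: give the elements of $\Gamma$ rapidly decreasing positive weights and symmetrize. Let $w_n$ be a product of $n$ independent elements of distribution $\mu$, so that $w_n$ has distribution $\mu^{*n}$. By Kingman's subadditive ergodic theorem~\cite{Kin}, there is a constant $\ell\ge0$, the \emph{drift}, such that
\begin{equation}\label{eq:drift}
|w_n|/n\longrightarrow\ell\quad\text{in probability.}
\end{equation}

We find elements of large translation length in a prescribed coset in three steps.

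\smallskip
\emph{Step 1: Obtain an action with positive drift.}

\begin{lem}\label{lem:drift}
Suppose that $\Gamma$ is not amenable and that, for some $B>0$ and all $R\ge0$, at most $Be^{BR}$ elements $g\in\Gamma$ satisfy $|g|\le R$. Then every admissible measure has positive drift.
\end{lem}

\begin{proof}
By Kesten's theorem~\cite{Kes}, convolution by $\mu$ on $\ell^2(\Gamma)$ has norm $\rho<1$. Hence $\mu^{*n}(g)\le\rho^n$ for all $g$, and the probability that $|w_n|\le\kappa n$ is at most $Be^{B\kappa n}\rho^n$. For small $\kappa>0$ this tends to $0$, so $\ell\ge\kappa$.
\end{proof}

\emph{Step 2: Show that words in random elements move the base point as far as possible.}

A \emph{word with constants} is an expression
\[
W=c_0\,y_1\,c_1\,y_2\cdots y_r\,c_r,\qquad r\ge1,\quad c_j\in\Gamma,\quad y_j\in\{x_1^{\pm1},\dots,x_m^{\pm1}\}.
\]
We call it \emph{regular of length $r$} if the word $y_1y_2\cdots y_r$, obtained by deleting the constants, is freely reduced. The following result is proved in Section~\ref{sec5}.

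\begin{straight}
Let $\Gamma$ be a countable group acting by isometries on a CAT(0) space, and let $\mu$ be an admissible measure with drift $\ell$. Let $W$ be a regular word of length $r$, and let $a_1,\dots,a_m$ be independent random elements of distribution $\mu^{*2n}$. Then
\[
\frac{|W(a_1,\dots,a_m)|}{2n}\longrightarrow r\ell\quad\text{in probability, as }n\to\infty.
\]
\end{straight}

\emph{Step 3: Pass from finitely many powers to the translation length.}

The Straightness Lemma controls only a fixed number of powers of a random element. This alone does not bound $\tau$ from below, because the first powers of a plane rotation through a small angle also look straight. The next condition excludes such behavior.

\begin{defin}
An isometry $g$ of $X$ is \emph{$C$-tame} if
\[
d(y,g^ky)\le C\,d(y,gy)+Ck\qquad\text{for all }y\in X\text{ and }k\ge1.
\]
The action of $\Gamma$ is \emph{tame} if for every $T\ge0$ there is a $C$ such that all $g\in\Gamma$ with $\tau(g)\le T$ are $C$-tame.
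\end{defin}

\begin{corl}[Delzant's Lemma for CAT(0) spaces]\label{cor:delzant}
Let $\Gamma$ be a countable group acting tamely on a CAT(0) space, with positive drift for some admissible measure. Let $K$ be a normal subgroup such that $\Gamma/K$ satisfies a law. Then $\tau$ is unbounded on every coset of $K$. In particular, every coset meets infinitely many conjugacy classes.
\end{corl}

\begin{proof}
Let $v$ be a law of $\Gamma/K$. After conjugating $v$, we may assume that it is cyclically reduced, say of length $r\ge1$. Suppose that $\tau$ is bounded on a coset $Ku$. Then there is a $C$ such that all elements of $Ku$ are $C$-tame. Fix an integer $k>C$.

The word $W=v\,u$ is regular of length $r$, and $W^k$ is regular of length $kr$. Take $a_1,\dots,a_m$ as in the Straightness Lemma and put $g_n=W(a_1,\dots,a_m)$. All values of $v$ lie in $K$, so $g_n\in Ku$. Therefore
\[
|g_n^k|\le C|g_n|+Ck.
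\]
Divide by $2n$ and apply the Straightness Lemma to $W^k$ and to $W$. We obtain $kr\ell\le Cr\ell$, which is impossible since $\ell>0$.
\end{proof}

\section{Subgroups of CAT(0) groups}\label{sec3}

Throughout this section, $\Lambda$ acts properly and cocompactly by isometries on a proper CAT(0) space $X$. We use the following known facts.

\begin{enumerate}
\item[(F1)] The displacement function $y\mapsto d(y,hy)$ of each $h\in\Lambda$ is convex. Its infimum is $\tau(h)$, and it is attained on a nonempty, closed, convex, $h$-invariant set $\Min(h)$~\cite[II.6.2, II.6.6, II.6.10]{BH}.
\item[(F2)] The group $\Lambda$ has finitely many conjugacy classes of finite subgroups~\cite[II.2.8]{BH}.
\item[(F3)] Every amenable subgroup of $\Lambda$ is finitely generated and virtually abelian. This combines~\cite[Corollary~B]{AB} with the ascending chain condition for virtually abelian subgroups~\cite[II.7.5]{BH}.
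\end{enumerate}

\begin{lem}\label{lem:tame}
The action of $\Lambda$ on $X$ is tame.
\end{lem}

\begin{proof}
Fix $T\ge0$ and a compact set $Q$ with $\Lambda Q=X$. Only finitely many elements of $\Lambda$ move some point of $Q$ by at most $T+1$. Choose $D>0$ such that $d(q,\Min(h'))<D$ for all these elements $h'$ and all $q\in Q$. Translating points into $Q$, we see that for all $h\in\Lambda$ and $z\in X$,
\begin{equation}\label{eq:D}
d(z,hz)\le T+1\quad\Longrightarrow\quad d(z,\Min(h))<D.
\end{equation}

Let $\tau(h)\le T$ and $y\in X$. Let $y_0$ be the projection of $y$ to $\Min(h)$, and put $R=d(y,y_0)$. Suppose that $R\ge D$, and let $z\in[y_0,y]$ be the point at distance $D$ from $y_0$. Then $d(z,\Min(h))=D$, so \eqref{eq:D} and convexity give
\[
T+1<d(z,hz)\le\tau(h)+\frac DR\,d(y,hy).
\]
Hence $R<D\,d(y,hy)$. Thus $R\le D\,d(y,hy)+D$ in all cases, and
\[
d(y,h^ky)\le2R+k\tau(h)\le2D\,d(y,hy)+(2D+T)k.\qedhere
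\]
\end{proof}

To treat automorphisms we need to allow finite extensions, which are not assumed to act on $X$.

\begin{prop}\label{prop:action}
Let $\Gamma$ be a group which is not virtually abelian and has a finite index subgroup that embeds in $\Lambda$. Then $\Gamma$ has a tame action on a CAT(0) space for which every admissible measure has positive drift.
\end{prop}

\begin{proof}
Choose a normal subgroup $G\le\Gamma$ of finite index $j$ which embeds in $\Lambda$, and regard it as a subgroup of $\Lambda$. Let $Y$ be the space of maps $f\colon\Gamma\to X$ such that $f(g\gamma)=gf(\gamma)$ for all $g\in G$. The group $\Gamma$ acts on $Y$ by $(cf)(\gamma)=f(\gamma c)$. Evaluation at coset representatives $\gamma_1=1,\gamma_2,\dots,\gamma_j$ identifies $Y$ with the CAT(0) space $X^j$. The action is isometric, and $g\in G$ acts on the $i$-th factor as $\gamma_ig\gamma_i^{-1}\in\Lambda$.

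By the \v Svarc--Milnor lemma, the number of elements of $\Lambda$ moving a base point of $X$ by at most $R$ grows at most exponentially in $R$. Looking at the first factor, we get the same bound for the action of $G$ on $Y$, and hence for that of $\Gamma$. By (F3), $G$ is not amenable, so neither is $\Gamma$. Lemma~\ref{lem:drift} gives positive drift.

Now let $c\in\Gamma$ have translation length at most $T$ on $Y$. Then $h=c^j$ lies in $G$, and it has translation length at most $jT$ on each factor. By Lemma~\ref{lem:tame}, it is $C_0$-tame on each factor, where $C_0$ depends only on $jT$. By Minkowski's inequality it is $C$-tame on $Y$, with $C=C_0\sqrt j$. Writing $k=qj+i$ with $0\le i<j$, we get for all $y\in Y$
\[
d(y,c^ky)\le d(y,h^qy)+j\,d(y,cy)\le(Cj+j)\,d(y,cy)+Ck.
\]
So the action is tame.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:2}]
Part (1) follows from Proposition~\ref{prop:action} and Corollary~\ref{cor:delzant}.

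For part (2), let $G\le\Lambda$, and suppose that $\varphi^j$ is conjugation by $p\in G$, where $j\ge1$. Form the mapping torus $\Gamma=G\rtimes\langle t\rangle$, in which $t$ has infinite order and $tgt^{-1}=\varphi(g)$. The element $z=p^{-1}t^j$ centralizes $G$, and $G\times\langle z\rangle$ has index $j$ in $\Gamma$. This subgroup embeds in $\Lambda\times\Z$, which acts properly and cocompactly on $X\times\R$. So Proposition~\ref{prop:action} applies to $\Gamma$, with $\Lambda\times\Z$ in place of $\Lambda$.

Since $\Gamma/G$ is abelian, Corollary~\ref{cor:delzant} shows that the coset $Gt$ meets infinitely many conjugacy classes. If $h=xg\varphi(x)^{-1}$, then $ht=x(gt)x^{-1}$. Therefore $R(\varphi)=\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:1}]
If $G\le\Lambda$ is virtually abelian, then it is finitely generated by (F3). Suppose that it is not virtually abelian. If $G$ satisfied a law, then Theorem~\ref{thm:2}(1) with $K=1$ would say that $\{1\}$ meets infinitely many conjugacy classes. So $G$ satisfies no law.

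A torsion subgroup of $\Lambda$ has finite exponent by (F2), so it satisfies a law. It is therefore finitely generated and virtually abelian, and hence finite.

It remains to consider the girth. Let $G=\langle s_1,\dots,s_m\rangle$ be a subgroup which is not virtually abelian, and give it an action with positive drift by Proposition~\ref{prop:action}. Fix $N\ge3$ and define words with constants in two variables $x,z$ by
\[
Y_i=z^{iN}\,x\,s_i\,x\,z^{iN},\qquad i=1,\dots,m.
\]
For all $a,b\in G$, the elements $a,b,Y_1(a,b),\dots,Y_m(a,b)$ generate $G$. We will choose $a$ and $b$ so that these elements satisfy no relation of length less than $N$.

Let $P$ be a nonempty reduced word of length less than $N$ in $m+2$ letters $x,z,y_1,\dots,y_m$. Write
\[
P=v_0\,y_{i_1}^{e_1}\,v_1\cdots y_{i_k}^{e_k}\,v_k,\qquad e_j=\pm1,
\]
where the $v_j$ are reduced, possibly empty, words in $x,z$. If $k=0$, then $P$ is a regular word. If $k\ge1$, substituting $Y_i$ for $y_i$ gives
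\begin{equation}\label{eq:P}
V_0\,(xs_{i_1}x)^{e_1}\,V_1\cdots(xs_{i_k}x)^{e_k}\,V_k,
\end{equation}
where $V_0$, $V_j$ for $0<j<k$, and $V_k$ are the free reductions of
\[
v_0z^{e_1i_1N},\qquad z^{e_ji_jN}\,v_j\,z^{e_{j+1}i_{j+1}N},\qquad z^{e_ki_kN}v_k.
\]

Each $v_j$ has length less than $N$. Hence $V_0$ ends with $z^{\pm1}$ and $V_k$ begins with $z^{\pm1}$. For the same reason, an intermediate word $V_j$ begins and ends with $z^{\pm1}$ if $v_j$ involves $x$. If instead $v_j=z^q$, then $V_j$ is the power of $z$ with exponent $(e_ji_j+e_{j+1}i_{j+1})N+q$. This exponent vanishes only if $q=0$, $i_j=i_{j+1}$ and $e_j=-e_{j+1}$, which is excluded because $P$ is reduced. So deleting the constants in \eqref{eq:P} leaves a reduced word, and \eqref{eq:P} is regular.

There are finitely many words $P$. Let $a,b$ be independent of distribution $\mu^{*2n}$. By the Straightness Lemma, with probability tending to $1$, the values at $(a,b)$ of all the corresponding regular words move the base point, and so are nontrivial. Any such pair $(a,b)$ gives the required generating set.
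\end{proof}

\begin{rem}
The number $m+2$ of generators does not depend on $N$. Thus suitable markings of $G$ converge to the free group of rank $m+2$ in the space of marked groups.
\end{rem}

\section{Results for finite-dimensional spaces}\label{sec4}

{\it In this section the spaces are complete, and the actions need not be proper or cocompact.}

The \emph{geometric dimension} of a CAT(0) space was defined by Kleiner~\cite{Kle} by induction on spaces of directions. It equals $k$ for $\R^k$, and it is at most $d$ for a $d$-dimensional Euclidean complex with finitely many shapes. By~\cite[Theorem~1.3]{CL}, it is at most $d$ if and only if every bounded subset has circumradius at most $\sqrt{d/(2d+2)}$ times its diameter. A bound on the geometric dimension is inherited by closed convex subsets, rescalings and ultralimits~\cite{CL}. A space has \emph{finite telescopic dimension} if the geometric dimensions of its asymptotic cones are bounded. In particular, this holds if the space has finite geometric dimension.

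A \emph{flat} is a convex subset isometric to some $\R^k$ with $k\ge0$. Actions of zero drift are described by the following theorem.

\begin{thm}[Izeki~\cite{Iz}]\label{thm:izeki}
Let a countable group $G$ act by isometries on a complete CAT(0) space $X$ which is proper or has finite telescopic dimension. Suppose that $G$ fixes no point of $\partial X$ and that some admissible measure has drift $0$. Then $G$ preserves a flat in $X$.\qed
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:3}]
Choose an admissible measure, and apply the Straightness Lemma to a reduced word $W$ which is a law of $G$. All values of $W$ are trivial, so the drift is $0$. Now apply Theorem~\ref{thm:izeki}.
\end{proof}

Both cases of Theorem~\ref{thm:4} will follow from one criterion. Its hypothesis is a form of tameness which survives rescaling.

\begin{prop}\label{prop:fix}
Let a finitely generated group $G$ act by isometries on a complete CAT(0) space $X$ of geometric dimension at most $d<\infty$. Suppose that there is a $C\ge1$ such that
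\begin{equation}\tag{$*$}\label{eq:star}
d(x,g^kx)\le C\,d(x,gx)\qquad\text{for all }g\in G,\ x\in X,\ k\ge1.
\end{equation}
Then $G$ has a fixed point in $X$.
\end{prop}

\begin{proof}
Let $S$ be a finite symmetric generating set. On any $G$-space put $\delta(y)=\max_{s\in S}d(y,sy)$. Let $\mathcal C$ be the class of nonempty complete CAT(0) $G$-spaces of geometric dimension at most $d$ which satisfy \eqref{eq:star} and on which $\delta\ge1$ everywhere. This class is closed under passing to nonempty closed convex invariant subsets. It is also closed under ultralimits taken at base points where $\delta$ is bounded. Assume that $G$ has no fixed point in $X$.

\emph{The class $\mathcal C$ is nonempty.} For each $n\ge1$ there is a point $x_n\in X$ such that $\delta\ge\delta(x_n)/2$ on the ball of radius $n\delta(x_n)$ about $x_n$. Otherwise, from any point $x$ we could move a distance at most $n\delta(x)$ and halve $\delta$. Repeating this would give a Cauchy sequence converging to a fixed point. Rescale the metric of $X$ by $2/\delta(x_n)$ and take an ultralimit based at the points $x_n$. The result belongs to $\mathcal C$.

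\emph{Some member of $\mathcal C$ has no fixed point at infinity.} Among the members of $\mathcal C$ of the form $Y\times\R^k$, with $G$ acting on $Y$ and acting trivially on $\R^k$, choose one with $k$ maximal. This is possible since $0\le k\le d$. Note that $Y\in\mathcal C$.

Suppose that $G$ fixes a point of $\partial Y$, represented by a ray $\rho$. For each $g$, the function $t\mapsto d(\rho(t),g\rho(t))$ is bounded. Hence $G$ acts on the ultralimit $Y_\omega$ of $(Y,\rho(n))$, and $Y_\omega\times\R^k\in\mathcal C$. The points $c(t)=(\rho(n+t))_n$ form a geodesic line in $Y_\omega$, and $d(c(t),gc(t))$ is bounded for each $g$. The union of the lines parallel to $c$ is therefore a closed convex invariant subset. It splits as $Y'\times\R$ by~\cite[II.2.14]{BH}, and $G$ preserves the splitting and acts on $\R$ by translations. These translations are trivial, because \eqref{eq:star} implies that each element has bounded orbits. Thus $Y'\times\R^{k+1}\in\mathcal C$, contrary to the choice of $k$. So $G$ fixes no point of $\partial Y$.

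\emph{The space $Y$ contains an invariant flat.} Let $\ell$ be the drift on $Y$ of the uniform measure on $S$, and take an integer $j>C$. Applying the Straightness Lemma to the words $x^j$ and $x$, we deduce from \eqref{eq:star} that $j\ell\le C\ell$. Hence $\ell=0$. By Theorem~\ref{thm:izeki}, $G$ preserves a flat $E\subseteq Y$.

\emph{The action on $E$ has a fixed point.} Each $g\in G$ has bounded orbits in $E$, so it acts as an orthogonal map about some origin. Let $\zeta$ be a complex eigenvalue of this map. Apply \eqref{eq:star} to $g^i$ and a nonzero vector in a corresponding invariant line or plane. This gives
\[
|\zeta^{ij}-1|\le C\,|\zeta^i-1|\qquad\text{for all }i,j\ge1.
\]
If $\zeta^i\ne1$, then the left side is at least $1$ for some $j$, so $|\zeta^i-1|\ge1/C$. It follows that $\zeta$ is a root of unity of order at most $2\pi C$. Thus the image of $G$ in the isometry group of $E$ has finite exponent. This image is linear over $\R$, so it is finite by Burnside's theorem. It therefore fixes a point of $E$, which contradicts $\delta\ge1$.
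\end{proof}

In a complex with finitely many shapes, an elliptic automorphism cannot rotate through an arbitrarily small angle. The next lemma makes this precise.

\begin{lem}\label{lem:complex}
Let $X$ be a CAT(0) piecewise Euclidean polyhedral complex with finitely many shapes. There is a constant $B$ such that every cellular isometry $g$ with a fixed point satisfies
\[
d(x,\Fix(g))\le B\,d(x,gx)\qquad\text{for all }x\in X.
\]
\end{lem}

\begin{proof}
Pass to the barycentric subdivision, which again has finitely many shapes. Let $d$ be its dimension, and let $D$ bound the diameters of its simplices. Give each vertex as its \emph{type} the dimension of the cell of which it is the barycenter. Then $g$ preserves types, and the vertices of a simplex have distinct types.

For a vertex $u$, let $\beta_u\colon X\to[0,1]$ be the barycentric coordinate at $u$. As there are finitely many shapes, there is an $L$ such that all $\beta_u$ are $L$-Lipschitz on all simplices, and hence on $X$. Put $B=(d+1)LD$.

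Let $z$ lie in the interior of a simplex $\sigma$, and let $u$ be a vertex of $\sigma$ moved by $g$. The vertex $g^{-1}u$ differs from $u$ and has the same type, so it is not in $\sigma$. Hence $\beta_u(gz)=\beta_{g^{-1}u}(z)=0$, and so $\beta_u(z)\le L\,d(z,gz)$. Let $f$ be the sum of $\beta_u(z)$ over the vertices of $\sigma$ moved by $g$. Then $f\le(d+1)L\,d(z,gz)$. If $f<1$, we can write $z=(1-f)z_0+fz_1$ with $z_0,z_1\in\sigma$, where $z_0$ lies in the face spanned by the fixed vertices. This face is fixed pointwise, and $d(z,z_0)\le Df$. We have shown that
\begin{equation}\label{eq:local}
d(z,gz)<\frac1{(d+1)L}\quad\Longrightarrow\quad d(z,\Fix(g))\le B\,d(z,gz).
\end{equation}

Now let $x\in X$, and let $y$ be its projection to the closed convex set $\Fix(g)$. For $0<s<1$, let $z\in[y,x]$ satisfy $d(y,z)=s\,d(y,x)$. Then $d(z,\Fix(g))=s\,d(x,\Fix(g))$, and convexity gives $d(z,gz)\le s\,d(x,gx)$. For small $s$ we may apply \eqref{eq:local} and divide by $s$.
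\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:4}]
In the first case, Lemma~\ref{lem:complex} gives
\[
d(x,g^kx)\le2\,d(x,\Fix(g))\le2B\,d(x,gx).
\]
In the second case, \eqref{eq:star} holds with $C$ equal to the exponent of $G$, by the triangle inequality. In both cases Proposition~\ref{prop:fix} applies.
\end{proof}

The Davis realization of a building of finite rank is a CAT(0) Euclidean complex with finitely many shapes~\cite{Dav}. This gives the statement conjectured in~\cite{Mar}.

\begin{corl}
Let a finitely generated group act by type-preserving automorphisms on a building of finite rank. If each element fixes a point of the Davis realization, then so does the whole group.\qed
\end{corl}

\section{Proof of the Straightness Lemma}\label{sec5}

We begin with a local-to-global estimate for broken geodesics. It takes the place of the hyperbolic estimate used in~\cite[Section~5]{SV}. Here the error grows quadratically with the number of segments, which is acceptable because that number will be fixed.

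\begin{lem}\label{lem:path}
Let $p_0,\dots,p_q$ be points of a CAT(0) space, and let $L>0$ and $0<\varepsilon<1$. Suppose that
\begin{align*}
(1-\varepsilon)L\le d(p_{i-1},p_i)&\le(1+\varepsilon)L&&\text{for }1\le i\le q,\\
d(p_{i-1},p_{i+1})&\ge2(1-\varepsilon)L&&\text{for }1\le i\le q-1.
\end{align*}
Then $d(p_0,p_q)\ge qL\bigl(1-\varepsilon-2(q-1)\sqrt\varepsilon\,\bigr)$.
\end{lem}

\begin{proof}
Let $m_i$ be the midpoint of $[p_{i-1},p_{i+1}]$. The CAT(0) inequality gives
\begin{align*}
d(p_i,m_i)^2&\le\tfrac12d(p_i,p_{i-1})^2+\tfrac12d(p_i,p_{i+1})^2-\tfrac14d(p_{i-1},p_{i+1})^2\\
&\le(1+\varepsilon)^2L^2-(1-\varepsilon)^2L^2=4\varepsilon L^2.
\end{align*}
Put $f_i=d(p_0,p_i)$. Since the distance from $p_0$ is a convex function,
\[
f_i\le d(p_0,m_i)+2\sqrt\varepsilon L\le\tfrac12(f_{i-1}+f_{i+1})+2\sqrt\varepsilon L.
\]
Thus $f_{i+1}-f_i\ge f_i-f_{i-1}-4\sqrt\varepsilon L$. As $f_1-f_0\ge(1-\varepsilon)L$, induction gives
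\[
f_i-f_{i-1}\ge(1-\varepsilon)L-4(i-1)\sqrt\varepsilon L.
\]
Summing over $1\le i\le q$ proves the lemma.
\end{proof}

Next we check that there is little cancellation between two independent walks, even when a constant is inserted between them. From now on $\Gamma$, $\mu$ and $\ell$ are as in the Straightness Lemma.

\begin{lem}\label{lem:pair}
Let $c\in\Gamma$, and let $h,h'$ be independent random elements of distribution $\mu^{*n}$. Then $|hch'|/n\to2\ell$ in probability.
\end{lem}

\begin{proof}
Since $\mu$ is symmetric and its support generates $\Gamma$, there is a $j\ge0$ with $\alpha=\mu^{*j}(c)>0$. In a walk of $2n+j$ steps, the product of the middle $j$ steps equals $c$ with probability $\alpha$, independently of the other steps. So for every $A\subseteq\Gamma$,
\[
\alpha\,\mathbb P(hch'\in A)\le\mathbb P(w_{2n+j}\in A).
\]
Fix $\varepsilon>0$ and take for $A$ the set of $g$ with $\bigl|\,|g|/n-2\ell\,\bigr|>\varepsilon$. The right side tends to $0$ by \eqref{eq:drift}.
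\end{proof}

The letters of a word are not independent when a variable is repeated. However, Lemma~\ref{lem:path} only involves neighboring segments, and these become independent once each letter is cut in half.

\begin{proof}[Proof of the Straightness Lemma]
Write $a_i=u_iv_i$, where $u_1,v_1,\dots,u_m,v_m$ are independent of distribution $\mu^{*n}$. In $W=c_0y_1c_1\cdots y_rc_r$, replace each letter $x_i$ by the two factors $u_i,v_i$, and each letter $x_i^{-1}$ by the two factors $v_i^{-1},u_i^{-1}$. This gives
\[
W(a_1,\dots,a_m)=b_0\,h_1\,b_1\,h_2\cdots h_{2r}\,b_{2r},
\]
where $b_{2j}=c_j$, $b_{2j-1}=1$, and each $h_k$ is one of the $u_i^{\pm1}$, $v_i^{\pm1}$. By the symmetry of $\mu$, each $h_k$ has distribution $\mu^{*n}$.

We claim that $h_k$ and $h_{k+1}$ are independent for every $k$. This is clear if they are the two halves of one letter. Otherwise they come from consecutive letters, and there are four cases:
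\[
\begin{array}{c|cccc}
\text{letters}&x_ix_j&x_i^{-1}x_j^{-1}&x_ix_j^{-1}&x_i^{-1}x_j\\ \hline
(h_k,h_{k+1})&(v_i,u_j)&(u_i^{-1},v_j^{-1})&(v_i,v_j^{-1})&(u_i^{-1},u_j)
\end{array}
\]
In the first two cases the pair is independent for all $i,j$. In the last two cases $i\ne j$, because $W$ is regular. This proves the claim.

Put $p_0=b_0o$ and $p_k=b_0h_1b_1\cdots b_{k-1}h_k\,o$ for $1\le k\le2r$. Up to additive errors bounded in terms of the constants $c_j$ alone, we have
\[
d(p_{k-1},p_k)=|h_k|,\qquad d(p_{k-1},p_{k+1})=|h_kb_kh_{k+1}|,
\]
and $d(p_0,p_{2r})=|W(a_1,\dots,a_m)|$. By \eqref{eq:drift}, the claim and Lemma~\ref{lem:pair},
\begin{equation}\label{eq:limits}
\frac{d(p_{k-1},p_k)}n\longrightarrow\ell,\qquad\frac{d(p_{k-1},p_{k+1})}n\longrightarrow2\ell
\end{equation}
in probability, for each of the finitely many values of $k$.

Fix $0<\varepsilon<1$. By the triangle inequality, $d(p_0,p_{2r})\le2rn(\ell+\varepsilon)$ with probability tending to $1$. If $\ell=0$, this suffices. If $\ell>0$, then \eqref{eq:limits} shows that the hypotheses of Lemma~\ref{lem:path} hold with $q=2r$ and $L=n\ell$, with probability tending to $1$. On that event,
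\[
d(p_0,p_{2r})\ge2rn\ell\bigl(1-\varepsilon-4r\sqrt\varepsilon\,\bigr).
\]
Since $r$ is fixed and $\varepsilon$ is arbitrary, the lemma follows.
\end{proof}

\section{Some conjectures}\label{sec6}

Our argument does not prove the Tits alternative. It treats any finite set of words at once, but the length of the walks must grow with the length of the words, so it does not produce one pair of elements satisfying no relation.

Theorem~\ref{thm:2}(2) leaves open the case of automorphisms of infinite outer order, whose mapping tori need not virtually embed in CAT(0) groups. We expect the conclusion to hold for them as well.

\begin{conjA}
Every CAT(0) group which is not virtually abelian has property $R_\infty$.
\end{conjA}

In Theorem~\ref{thm:4}, the hypotheses on the shapes and on the exponent serve to exclude rotations through small angles. Without them we have no substitute for \eqref{eq:star}, and our method does not decide the following general form of the conjecture of Norin, Osajda and Przytycki.

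\begin{conjB}
Every isometric action of a finitely generated torsion group on a complete CAT(0) space of finite geometric dimension has a fixed point.
\end{conjB}

\end{document}
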